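# SHARP ENTROPY CONDITIONS FOR UNIQUENESS OF SOLUTIONS OF THE STOCHASTIC NAVIER–STOKES EQUATION WITH SPACE-TIME WHITE NOISE

Claude

*Autonomous unpublished manuscript*

For the two-dimensional Navier–Stokes equation driven by space-time white noise, pathwise uniqueness is known among solutions whose law at each time is the Gaussian enstrophy measure $\mu_\nu$. We determine how far this hypothesis can be weakened. Time-integrable relative entropy with respect to $\mu_\nu$ suffices, with no spatial regularity required of the paths. For paths continuous in a subcritical or critical Besov space of order $-s$, the exact condition on the densities is $L(\log L)^{s/(1+s)}$. Below either threshold there are infinitely many strong solutions with marginals equivalent to $\mu_\nu$.

**1. Introduction.** The Navier–Stokes equation on the two-dimensional torus, forced by space-time white noise, preserves the Gaussian measure $\mu_\nu$ built from the enstrophy. Albeverio and Cruzeiro [1] constructed weak solutions. Da Prato and Debussche [11] constructed strong solutions for $\mu_\nu$-a.e. initial velocity, and global existence was extended to all subcritical data in [16, 12]. In these works uniqueness is subject to a regularity condition on $u-z$, where $z$ solves the linear equation. Lü and Zhu [13] obtained a critical condition of this type, $u-z\in C_tL^2\cap L^2_tH^\zeta$ with $\zeta>0$. They also proved nonuniqueness when $C_tL^2$ is replaced by the supercritical space $C_tL^p$, $p<2$.

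The theorem of Albeverio and Ferrario [2] does not involve $z$. It gives pathwise uniqueness in $C([0,\infty);\mathcal B^{-s}_{pq})$, for suitable subcritical Besov spaces, provided that $u(t)$ has law exactly $\mu_\nu$ for every $t$. However, the nonlinear term is defined $\mu_\nu$-a.e., so the equation makes sense as soon as $u(t)$ has some density $\rho_t$ with respect to $\mu_\nu$. One would like to know whether this alone gives uniqueness.

We show that it does not, and we find what has to be added. For a concave nondecreasing function $\Psi$, consider the solutions satisfying

$$\int_0^T\!\!\int\rho_t\,\Psi(\log^+\rho_t)\,d\mu_\nu\,dt<\infty\qquad\text{for all }T.\tag{1.1}$$

Our main result, Theorem 5.2, gives the following necessary and sufficient conditions for pathwise uniqueness among them.

- With no condition on the paths beyond continuity of each Fourier coefficient: $\liminf_{r\to\infty}\Psi(r)/r>0$.
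- For paths continuous in $\mathcal B^{-s}_{pq}$, where $s>0$ and $s+2/p\le1$ (with $p,q<\infty$ in case of equality): $\liminf_{r\to\infty}\Psi(r)/r^{s/(1+s)}>0$.
- For paths continuous in all Besov spaces of negative order: $\liminf_{r\to\infty}\Psi(r)/r^\theta>0$ for some $\theta>0$.

The theorem of [2] is the case $\rho_t\equiv1$. In the space $\mathcal B^{-1/6}_{33}$ chosen there, uniqueness holds for $\Psi(r)=r^{1/7}$ and fails whenever $\Psi(r)=o(r^{1/7})$. For a fixed supercritical Besov space we obtain bounds on the threshold but not its value; see Remark 5.1.

The exponent has a simple heuristic explanation. A wave of frequency $\lambda$ that is bounded in $\mathcal B^{-s}_{pq}$ can have amplitude $\lambda^s$. To exert a force of order one on the low modes, it must be present for a fraction $\lambda^{-2s}$ of the time. While it is present, it costs an entropy $\lambda^{2+2s}$. So the relevant quantity is $\lambda^{-2s}\Psi(\lambda^{2+2s})$.

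Several of our tools come from earlier work. Gaining regularity through a linear paraproduct equation is a device of deterministic uniqueness theory; see Chemin [5] and May [15]. The counterexamples use the cascade from high to low Fourier modes of Christ [9], together with the concentration in time and the temporal corrector of Cheskidov and Luo [8]. Errors are measured in expectation, as in [6]. For the deterministic equation, nonuniqueness in Besov spaces of negative order is due to Cheskidov and Hou [7]. Our densities are estimated by the time-shifted Girsanov method of Mattingly and Suidan [14]; see also [10].

Section 2 fixes the setting. Section 3 turns condition (1.1) into information on individual paths. Uniqueness is proved in Section 4 and nonuniqueness in Section 5. The Appendix contains a trilinear estimate and the Girsanov argument.

**2. The Navier–Stokes equation.** Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ and $\mathbb Z^2_0=\mathbb Z^2\setminus\{0\}$, and let $\mathbb Z^2_+\subset\mathbb Z^2_0$ contain one point of each pair $\pm k$. With $k^\perp=(-k_2,k_1)$, put

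$$e_k(\xi)=\frac{ik^\perp}{2\pi|k|}e^{ik\cdot\xi},\qquad k\in\mathbb Z^2_0,$$

so that $\overline{e_k}=e_{-k}$. We denote by $\mathcal S$ the space of all formal series $x=\sum_kx_ke_k$ with $x_{-k}=\overline{x_k}$, endowed with the product topology. It contains all real divergence-free vector distributions of mean zero. The Stokes operator is given by $(Ax)_k=|k|^2x_k$, and $P_N$ is the projection onto the modes $|k|\le N$. The Sobolev space $\mathcal H^a$ has norm $|x|_a=(\sum_k|k|^{2a}|x_k|^2)^{1/2}$, while $\|\cdot\|_p$ is the norm of $L^p(\mathbb T^2)$.

Let $\Delta_j$, $j\ge0$, be smooth Littlewood–Paley blocks supported in $2^{j-1}<|k|<2^{j+1}$. The norm of $\mathcal B^a_{pq}\subset\mathcal S$ is the $\ell^q$ norm of $(2^{ja}\|\Delta_jx\|_p)_j$. We write $\mathcal C^a=\mathcal B^a_{\infty\infty}$ and $\mathcal C^{0-}=\bigcap_{\varepsilon>0}\mathcal C^{-\varepsilon}$. The Fréchet space $\mathcal C^{0-}$ embeds in every $\mathcal B^{-s}_{pq}$ with $s>0$.

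We use the symmetric form $B(x,y)=\frac12\Pi\nabla\cdot(x\otimes y+y\otimes x)$ of the nonlinearity, where $\Pi$ is the Leray projection. Its components are

$$B_k(x,y)=\sum_{h+l=k}c(h,l)x_hy_l,\qquad c(h,l)=\frac{(h^\perp\cdot l)(|h|^2-|l|^2)}{4\pi|h||l||h+l|}.\tag{2.1}$$

For $h+l=k$ we have $|h^\perp\cdot l|\le|k|\min(|h|,|l|)$ and $\big||h|^2-|l|^2\big|\le2|k|\max(|h|,|l|)$. Hence

$$|c(h,l)|\le|h+l|.\tag{2.2}$$

In particular the series (2.1) converges absolutely if $x\in\mathcal H^{-a}$ and $y\in\mathcal H^a$ for some $a$.

Let $\mathcal D$ be the Borel set of those $x\in\mathcal S$ for which

$$B_k(x):=\lim_{n\to\infty}B_k(P_{2^n}x,P_{2^n}x)$$

exists for every $k$. We set $B(x)=0$ outside $\mathcal D$. If $x\in\mathcal D\cap\mathcal C^{0-}$ and $y\in\mathcal H^a$ with $a>0$, then absolute convergence gives $x+y\in\mathcal D$ and

$$B(x+y)=B(x)+2B(x,y)+B(y,y).\tag{2.3}$$

Fix $\nu>0$, and let $w$ be a cylindrical Wiener process in $\mathcal H^0$. We study

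$$du+[\nu Au+B(u)]\,dt=dw.\tag{2.4}$$

A *solution* is a process $u$ with paths in $C([0,\infty);\mathcal S)$ such that, almost surely, $u(t)\in\mathcal D$ for a.e. $t$, each $B_k(u(\cdot))$ is locally integrable on $[0,\infty)$, and

$$u_k(t)=u_k(0)-\int_0^t[\nu|k|^2u_k(\tau)+B_k(u(\tau))]\,d\tau+w_k(t)\qquad\text{for all }k,t.$$

It is *strong* if $u(0)$ is independent of $w$ and $u$ is adapted to the filtration generated by $u(0)$ and $w$. Adaptedness will play no role in the uniqueness theorems.

We write $\lesssim$ for an inequality up to a constant. Besides Bernstein's inequalities, we need the following standard heat and product estimates ([3], Chapter 2; they hold equally on the torus). For $1\le p\le\infty$,

$$\|e^{-\nu tA}\Delta_jx\|_p\lesssim e^{-c4^jt}\|\Delta_jx\|_p,\qquad\|e^{-\nu tA}x\|_{\mathcal B^a_{p1}}\lesssim t^{-(a-b)/2}\|x\|_{\mathcal B^b_{p\infty}}\quad(a>b),\tag{2.5}$$

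$$\|\Delta_jB(x,y)\|_p\lesssim2^j\|x\otimes y\|_p,\tag{2.6}$$

$$\|B(x,y)\|_{\mathcal B^{-1-\varepsilon}_{p\infty}}\lesssim\|x\|_{\mathcal C^{-\varepsilon}}\|y\|_{\mathcal B^a_{p\infty}}\quad(0<\varepsilon<a).\tag{2.7}$$

**3. The enstrophy measure and entropies relative to it.** Let $\mu_\nu$ be the centered Gaussian measure with covariance $(2\nu A)^{-1}$. Under $\mu_\nu$ the variables $x_k$, $k\in\mathbb Z^2_+$, are independent complex Gaussians with $\mathbb E|x_k|^2=(2\nu|k|^2)^{-1}$. The Cameron–Martin norm is $\sqrt{2\nu}\,|\cdot|_1$. We begin with a known fact [11, 2].

PROPOSITION 3.1. *We have $\mu_\nu(\mathcal D\cap\mathcal C^{0-})=1$. For every $\varepsilon>0$, the function*

$$N_\varepsilon(x)=\|x\|_{\mathcal C^{-\varepsilon}}+\|B(x)\|_{\mathcal C^{-1-\varepsilon}}$$

*has finite moments of all orders under $\mu_\nu$.*

PROOF. The sequence $(B_k(P_Nx))_N$ is a martingale. By (2.2) its second moments are bounded by a constant times

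$$|k|^2\sum_{h+l=k}|h|^{-2}|l|^{-2}\lesssim\log(1+|k|)$$

(see [2], Proposition A.1). It therefore converges a.s. and in $L^2$. The limits are orthogonal for distinct $k$, so

$$\mathbb E|\Delta_jB(x)(\xi)|^2\lesssim(1+j)4^j,\qquad\mathbb E|\Delta_jx(\xi)|^2\lesssim1.$$

Gaussian hypercontractivity and Bernstein's inequality give, for every $n\ge2$,

$$\mathbb E\|\Delta_jB(x)\|_\infty^n\lesssim4^j(1+j)^{n/2}2^{jn},\qquad\mathbb E\|\Delta_jx\|_\infty^n\lesssim4^j.$$

It remains to take $n>2/\varepsilon$ and sum over $j$. □

From now on $z$ is the stationary solution of $dz+\nu Az\,dt=dw$, with $z(0)$ of law $\mu_\nu$ and independent of $w$. We enlarge the probability space if necessary. Almost surely,

$$z\in C([0,\infty);\mathcal C^{0-}),\qquad z(t)\in\mathcal D\text{ for a.e. }t,\qquad B(z)\in L^n(0,T;\mathcal C^{-1-\varepsilon})\tag{3.1}$$

for all finite $n,T$ and all $\varepsilon>0$. The first property is standard [11]. The other two follow from Proposition 3.1 and stationarity.

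A *gauge* is a continuous, concave, nondecreasing function $\Psi:[0,\infty)\to[0,\infty)$ with $\Psi(0)=0$. A gauge is subadditive and satisfies $\Psi(ar)\le a\Psi(r)$ for $a\ge1$. If a random variable $X$ has law $\rho\,\mu_\nu$, we put

$$\operatorname{Ent}_\Psi(X)=\int\rho\,\Psi(\log^+\rho)\,d\mu_\nu.$$

If the law of $X$ is not absolutely continuous, we put $\operatorname{Ent}_\Psi(X)=\infty$. A solution is *of class* $\Psi$ if

$$\int_0^T\operatorname{Ent}_\Psi(u(t))\,dt<\infty\qquad\text{for all }T.$$

For $\Psi(r)=r^\theta$, $0<\theta\le1$, we write $\operatorname{Ent}_\theta$ and speak of the class $L(\log L)^\theta$. The quantity $\operatorname{Ent}_1$ differs from the usual relative entropy by at most $1/e$. The gauge $\Psi=0$ requires only absolute continuity for a.e. $t$. In any of these classes, modifying $B$ on a $\mu_\nu$-null set does not change the notion of solution.

LEMMA 3.1. *Let $\mathbb P'=R\,\mathbb P$ be two probability measures, and let $X$ have law $\mu_\nu$ under $\mathbb P$. Then, under $\mathbb P'$,*

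$$\operatorname{Ent}_\Psi(X)\le\mathbb E'\Psi(\log^+R)+\Psi(1).$$

PROOF. Let $\rho$ be the density of $X$ under $\mathbb P'$. Then $\log^+\rho(X)\le\log^+R+\rho(X)/R$ holds $\mathbb P'$-a.s., and $\mathbb E'[\rho(X)/R]\le1$. Apply subadditivity and Jensen's inequality. □

By Proposition 3.1 and inner regularity, we can fix a set $K\subset\mathcal D\cap\mathcal C^{0-}$, compact in $\mathcal H^{-1}$, such that $\mu_\nu(K)\ge\frac12$ and every $N_\varepsilon$ is bounded on $K$. Indeed, it suffices to discard, for each $n\ge1$, a set of measure at most $2^{-n-2}$ outside which $N_{1/n}$ is bounded. Define

$$\Phi(x)=\inf\{|g|_1:\ x-g\in K\}\in[0,\infty].$$

The infimum is attained when it is finite, and the sets $\{\Phi\le r\}$ are compact in $\mathcal H^{-1}$.

PROPOSITION 3.2. *For $0<\theta\le1$ and every $\mathcal S$-valued random variable $X$,*

$$\mathbb E\,\Phi(X)^{2\theta}\lesssim1+\operatorname{Ent}_\theta(X).$$

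*Consequently, a solution of class $L(\log L)^\theta$ satisfies $\Phi(u(\cdot))\in L^{2\theta}(0,T)$ for all $T$, almost surely.*

PROOF. Borell's inequality [4] states that, if a set has Gaussian measure at least $\frac12$, then its sum with the Cameron–Martin ball of radius $t$ has measure at least $1-e^{-t^2/2}$. Thus $\mu_\nu(\Phi>r)\le e^{-\nu r^2}$, and $V=\nu\Phi^2/2$ satisfies $\int e^Vd\mu_\nu\le2$.

Let $X$ have density $\rho$. On $\{\rho>0\}$ we have $V\le\log^+\rho+e^V/\rho$, and therefore

$$V^\theta\le(\log^+\rho)^\theta+1+e^V/\rho.$$

Integrating against $\rho\,\mu_\nu$ gives the first claim. The second follows by Fubini's theorem. □

**4. Pathwise uniqueness.** We first check that the classes just defined contain the usual solution. Da Prato and Debussche [11] prove that, for initial law $\mu_\nu$, equation (2.4) has a global strong solution $U$ such that $U(t)$ has law $\mu_\nu$ for every $t$. Their nonlinear term agrees with ours by (2.3). By Proposition 3.1, $B(U)$ has the integrability stated for $B(z)$ in (3.1). Duhamel's formula for $U-z$ then gives $U\in C([0,\infty);\mathcal C^{0-})$.

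Reweighting the probability by $\rho_0(U(0))$ gives the solution with initial law $\rho_0\mu_\nu$. By Lemma 3.1 it satisfies

$$\sup_t\operatorname{Ent}_\Psi(U(t))\le\operatorname{Ent}_\Psi(U(0))+\Psi(1).$$

Thus every initial law with finite $\operatorname{Ent}_\Psi$ gives rise to a solution of class $\Psi$.

Our first uniqueness theorem assumes no spatial regularity of the paths.

THEOREM 4.1. *Let $u,\tilde u$ be solutions of class $L\log L$, defined on the same probability space, with the same Wiener process and with $u(0)=\tilde u(0)$. Then $u=\tilde u$ almost surely.*

PROOF. Fix $T$. By Proposition 3.2 we may fix a pair of paths for which $\varphi=\Phi(u)+\Phi(\tilde u)\in L^2(0,T)$. The difference $v=u-\tilde u$ has absolutely continuous components, and

$$v'+\nu Av=-b,\qquad b=B(u)-B(\tilde u),\qquad v(0)=0.$$

*Step* 1. Let $x=\zeta+g$ with $\zeta\in K$ and $|g|_1=\Phi(x)$. By (2.7) and the embedding $L^{4/3}\subset H^{-1/2}$,

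$$|B(\zeta)+2B(\zeta,g)|_{-3/2}\lesssim1+|g|_1,\qquad|B(g,g)|_{-1/2}\lesssim\|g\|_4\|\nabla g\|_2\lesssim|g|_1^2.$$

Hence, by (2.3), for a.e. $t$,

$$|\langle b,A^{-1/2}P_Nv\rangle|\lesssim(1+\varphi)|P_Nv|_{1/2}+\varphi^2|P_Nv|_{-1/2}.\tag{4.1}$$

It follows that

$$\frac d{dt}|P_Nv|^2_{-1/2}+\nu|P_Nv|^2_{1/2}\lesssim(1+\varphi^2)(1+|P_Nv|^2_{-1/2}),$$

uniformly in $N$. By Gronwall's lemma, $v\in L^\infty(0,T;\mathcal H^{-1/2})\cap L^2(0,T;\mathcal H^{1/2})$. Dominated convergence, based on (4.1), now yields

$$|v(t)|^2_{-1/2}+2\nu\int_0^t|v|^2_{1/2}\,d\tau=-2\int_0^t\langle b,A^{-1/2}v\rangle\,d\tau.\tag{4.2}$$

*Step* 2. For a.e. $t$ we have $\tilde u(t)\in\mathcal D\cap\mathcal C^{0-}$ and $v(t)\in\mathcal H^{1/2}$, so (2.3) gives $b=B(u+\tilde u,v)$. Write $u+\tilde u=\zeta+g$ with $\zeta\in K+K$ and $|g|_1\le\varphi$. By (2.7) with $\varepsilon=\frac18$, we have $|B(\zeta,v)|_{-5/4}\lesssim|v|_{1/4}$. Using Proposition A.1 for the term containing $g$, and then interpolating, we get

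$$|\langle b,A^{-1/2}v\rangle|\le C|v|^2_{1/4}+C\varphi|v|_0^2\le\nu|v|^2_{1/2}+C'(1+\varphi^2)|v|^2_{-1/2}.$$

We insert this in (4.2). Gronwall's lemma gives $v=0$. □

When the paths are continuous in a Besov space, less entropy is needed. We consider $1\le p,q\le\infty$ and $s>0$ such that

$$s+\frac2p<1,\qquad\text{or}\qquad s+\frac2p=1\ \text{ and }\ p,q<\infty.\tag{4.3}$$

In both cases $s<1$ and $p>2$.

THEOREM 4.2. *Assume* (4.3) *and let $\theta=s/(1+s)$. Let $u,\tilde u$ be solutions of class $L(\log L)^\theta$ with paths in $C([0,\infty);\mathcal B^{-s}_{pq})$, defined on the same probability space, with the same Wiener process and with $u(0)=\tilde u(0)$. Then $u=\tilde u$ almost surely.*

PROOF. We fix paths for which (3.1) holds and $\Phi(u),\Phi(\tilde u)\in L^{2\theta}(0,T)$ for all $T$. Constants may depend on these paths. All the hypotheses on the paths are preserved by time shifts. By continuity it is therefore enough to prove that $u=\tilde u$ on some interval $[0,T]$ with $0<T\le1$.

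*Step* 1. *Integrability of $B(u)$.* Define $p_0>2$ by $1/p_0=\theta/2+(1-\theta)/p$, and fix $m$ with $1<m<\min(2,p_0/2)$. For a.e. $t\le1$, write $u(t)=\zeta+g$ with $\zeta\in K$ and $|g|_1=\Phi(u(t))$. Then $\|g\|_{\mathcal B^{-s}_{p\infty}}\lesssim1$.

Put $J=(1+\Phi(u(t)))^{1/(1+s)}$. Since $\theta=s(1-\theta)$,

$$\|\Delta_jg\|_2\lesssim J^s\min\{J2^{-j},(2^j/J)^s\},\qquad\|\Delta_jg\|_{p_0}\lesssim(2^{-j}J^{1+s})^\theta\,2^{js(1-\theta)}=J^s.$$

As $2<2m<p_0$, interpolation gives a bound for $\|\Delta_jg\|_{2m}$ that decays geometrically on both sides of $2^j=J$. Hence $\|g\|_{2m}\lesssim J^s$. The first bound and $s<1$ also give $\|g\|_{\mathcal B^s_{2\infty}}\lesssim J^{2s}$. By (2.3), (2.6) and (2.7), for $0<\varepsilon<s$,

$$\|B(u(t))\|_{\mathcal B^{-1-\varepsilon}_{m\infty}}\lesssim J^{2s}=(1+\Phi(u(t)))^{2\theta}.\tag{4.4}$$

The right-hand side belongs to $L^1(0,1)$.

*Step* 2. *A linear equation for $y=u-z$.* Choose $r\in[4,\infty)$ whose conjugate exponent satisfies $r'\le m$. We also require $r\ge p$ if $p<\infty$, and $1-2/r>s$ if $p=\infty$. Then fix

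$$\sigma=1-\frac2r<b<a<1,\qquad0<\varepsilon<\min\Big(s,1-a,\frac1r\Big),\qquad\gamma=\frac{a+\sigma}2<1.$$

We claim that

$$\lim_{j\to\infty}\ \sup_{t\le1}2^{-j\sigma}\|\Delta_jy(t)\|_r=0.\tag{4.5}$$

The contribution of $z$ is handled by (3.1), and that of $u$ is clear when $p=\infty$. When $p<\infty$, Bernstein's inequality gives

$$2^{-j\sigma}\|\Delta_ju\|_r\lesssim2^{-j(1-2/p)}\|\Delta_ju\|_p.$$

By (4.3) this tends to zero uniformly in $t$. In the case of equality we use that $u([0,1])$ is compact in $\mathcal B^{-s}_{pq}$ and that $q<\infty$.

Put $y^{(i)}=\Delta_iy+2\sum_{j<i}\Delta_jy$. By (4.5) and $\sigma>0$, there is a sequence $\eta_i\downarrow0$ such that

$$\sup_{t\le1}\big(\|y^{(i)}(t)\|_r+\|\Delta_iy(t)\|_r\big)\le\eta_i2^{i\sigma}.$$

Let $X_T=L^1(0,T;\mathcal B^b_{r'1})$, and let $Y_T\subset X_T$ be the Banach space with norm

$$\|f\|_{Y_T}=\operatorname*{ess\,sup}_{0<t<T}\,t^\gamma\|f(t)\|_{\mathcal B^a_{r\infty}}.$$

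Componentwise we have

$$y(t)=e^{-\nu tA}y(0)-\int_0^te^{-\nu(t-\tau)A}B(u(\tau))\,d\tau.\tag{4.6}$$

Since $b+\sigma<2$ and $b+1+\varepsilon<2$, the estimates (2.5), (4.4) and (4.5) show that $y\in X_1$. For a.e. $t$, then,

$$\|\Delta_jy\|_2^2\le\|\Delta_jy\|_r\|\Delta_jy\|_{r'}=O(2^{-j(b-\sigma)}),$$

so $y(t)$ belongs to a Sobolev space of positive order.

Define the linear operators

$$Q(t)f=2B(z(t),f)+\sum_iB(y^{(i)}(t),\Delta_if),\qquad(\mathcal Lf)(t)=-\int_0^te^{-\nu(t-\tau)A}Q(\tau)f(\tau)\,d\tau.$$

By the symmetry of $B$ and (2.3), we have $B(u)=B(z)+Qy$ for a.e. $t$. Thus (4.6) becomes

$$y=y^*+\mathcal Ly,\qquad y^*(t)=e^{-\nu tA}y(0)-\int_0^te^{-\nu(t-\tau)A}B(z(\tau))\,d\tau.\tag{4.7}$$

*Step* 3. *Regularity of $y$.* Let $(\alpha,n,\kappa)$ be either $(b,r',1)$ or $(a,r,\infty)$. In both cases $1/n+1/r\le1$. The block $\Delta_jB(y^{(i)},\Delta_if)$ vanishes unless $i\ge j-2$. By (2.6) and the inequalities of Hölder and Bernstein, its $L^n$ norm is at most $C2^{j(2-\sigma)}\eta_i2^{i\sigma}\|\Delta_if\|_n$. Using (2.7) for $B(z,f)$, we obtain

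$$2^{j\alpha}\|\Delta_jQf\|_n\lesssim4^j\Big(2^{-j(1-a-\varepsilon)}\|f\|_{\mathcal B^\alpha_{n\infty}}+\sum_{i\ge j-2}\eta_i\,2^{(j-i)(\alpha-\sigma)}\,2^{i\alpha}\|\Delta_if\|_n\Big).$$

Put $\delta_j=\eta_{(j-2)^+}+2^{-j(1-a-\varepsilon)/2}$, so that $\delta_j\to0$. Since $\alpha>\sigma$, Young's inequality for sequences gives

$$\Big\|\big(\delta_j^{-1}4^{-j}2^{j\alpha}\|\Delta_jQ(t)f\|_n\big)_j\Big\|_{\ell^\kappa}\lesssim\|f\|_{\mathcal B^\alpha_{n\kappa}},\qquad t\le1.$$

We combine this with (2.5) and with the elementary bounds

$$\int_0^T4^je^{-c4^j\tau}d\tau\lesssim\min(1,4^jT),\qquad\int_0^t4^je^{-c4^j(t-\tau)}\tau^{-\gamma}d\tau\lesssim t^{-\gamma}\min(1,4^jt).$$

It follows that the norm of $\mathcal L$, both on $X_T$ and on $Y_T$, is at most $C\sup_j\delta_j\min(1,4^jT)$. This tends to zero with $T$.

Next, $\|y^*\|_{Y_T}\to0$ as $T\to0$. Indeed, the integral in (4.7) is bounded in $\mathcal C^a$, by (3.1) and $a+\varepsilon<1$. For the other term and $t\le T$,

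$$t^\gamma2^{ja}\|e^{-\nu tA}\Delta_jy(0)\|_r\lesssim\eta_j(4^jt)^\gamma e^{-c4^jt}\lesssim\eta_j\min(1,4^jT)^\gamma.$$

For small $T$, the only solution of (4.7) in $X_T$ is $\sum_{n\ge0}\mathcal L^ny^*$, and this series converges in $Y_T$. Hence $y\in Y_T$, and $\|y\|_{Y_T}\to0$ as $T\to0$. The same holds for $\tilde y=\tilde u-z$, with the same exponents.

*Step* 4. *Comparison.* Let $Z=\mathcal B^{1/r}_{r1}\subset L^{2r}$ and $\beta=\frac12(\sigma+\frac1r)=\frac12(1-\frac1r)$. Interpolating between $\mathcal B^{-\sigma}_{r\infty}$ and $\mathcal B^a_{r\infty}$, we find that

$$\varpi(T):=\operatorname*{ess\,sup}_{0<t<T}\,t^\beta\big(\|y(t)\|_Z+\|\tilde y(t)\|_Z\big)\to0\qquad\text{as }T\to0.$$

Let $v=y-\tilde y$. Then $B(u)-B(\tilde u)=2B(z,v)+B(y+\tilde y,v)$ for a.e. $t$. By (2.5)–(2.7),

$$\|v(t)\|_Z\lesssim\int_0^t\Big[(t-\tau)^{\beta-1-\varepsilon/2}+\varpi(T)(t-\tau)^{\beta-1}\tau^{-\beta}\Big]\|v(\tau)\|_Z\,d\tau.$$

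Since $\varepsilon/2<\beta<\frac12$, the finite number $V=\operatorname{ess\,sup}_{t<T}t^\beta\|v(t)\|_Z$ satisfies

$$V\lesssim\big(T^{\beta-\varepsilon/2}+\varpi(T)\big)V.$$

Therefore $V=0$ for small $T$. □

REMARK 4.1. A family $\{u^x\}$ of solutions with invariant measure $\mu_\nu$, as in [2], is a single solution on the product space with measure $\mu_\nu\otimes\mathbb P$, and its densities are $\rho_t\equiv1$. So either theorem above contains Theorem 4.2 of [2].

**5. Nonuniqueness.** We now show that neither entropy condition can be weakened. Fix a gauge $\Psi$ and a nondecreasing function $M:[1,\infty)\to[1,\infty)$ such that

$$\liminf_{\lambda\to\infty}\frac{1+\Psi(\lambda^2M(\lambda)^2)}{M(\lambda)^2}=0.\tag{5.1}$$

In particular $M(\lambda)\to\infty$. Set

$$\|x\|_M=\sum_k\frac{|x_k|}{M(|k|)},\qquad\omega_k=\frac1{|k|^4M(|k|)}.$$

We shall correct $z$ into a solution of (2.4), one Fourier mode at a time. We work on $[0,1]$, with the filtration $(\mathcal F_t)$ generated by $z$, or equivalently by $z(0)$ and $w$. For $\mathcal S$-valued processes put

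$$[f]=\sum_k\omega_k\,\mathbb E\int_0^1|f_k|\,dt,\qquad\Lambda(f,g)=\sum_k\omega_k|k|\,\mathbb E\int_0^1\sum_{h+l=k}|f_h||g_l|\,dt.$$

By (2.2), $[B(f,g)]\le\Lambda(f,g)$. The proof of Proposition 3.1 shows that $[B(z)]<\infty$ and that $[B(P_Nz)-B(z)]\to0$.

We call a process $d$ *elementary, with delay* $\delta>0$, if:

- its nonzero components lie in a finite nonrandom set and are Lipschitz in $t$, with a nonrandom constant;
- $d(t)=0$ for $t\le\delta$ and for $t=1$;
- $d(t)$ is $\mathcal F_{t-\delta}$-measurable for $t>\delta$.

For such a process define

$$I(d)=\int_0^1\sup_\Omega\sum_k|d_k(t)|\,dt,\qquad\kappa_d(t)^2=\sup_\Omega\sum_k(2\nu|k|^2+\delta^{-1})|d_k(t)|^2.$$

Since $\omega_k|k|^2\le1$ and $\sum_k\omega_k|k|<\infty$,

$$[Ad]\le I(d),\qquad\Lambda(d,f)\lesssim I(d)\sup_{k,t}\mathbb E|f_k(t)|.\tag{5.2}$$

LEMMA 5.1. *Let $k\in\mathbb Z^2_+$, and let $F=fe_k+\bar fe_{-k}$ be progressively measurable with $[F]<\infty$. For every $\varepsilon>0$ there exist an elementary process $d$, a number $R$ and a nonrandom Borel set $E\subset[0,1]$ such that*

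(i) $\sup_{t,\Omega}\|d(t)\|_M\le\varepsilon$ *and* $I(d)\le\varepsilon$;

(ii) $[d'+B(d,d)+F]\le\varepsilon$;

(iii) $\Lambda(d,d)\le8\pi[F]+\varepsilon$;

(iv) $\kappa_d\le\varepsilon+R\mathbf 1_E$ *and* $|E|\,(1+\Psi(R^2))\le\varepsilon$.

PROOF. *Step* 1. Truncate $f$ at a large level, and divide $[0,1]$ into intervals of equal length $\delta$. On each interval, let $f^\circ$ be the average of the truncated process over the interval two places earlier. On the first two intervals let $f^\circ=0$. Then $f^\circ$ is bounded, and $f^\circ(t)$ is $\mathcal F_{t-\delta}$-measurable for $t\ge\delta$. We choose the level and $\delta$ so that $F^\circ=f^\circ e_k+\overline{f^\circ}e_{-k}$ satisfies

$$[F-F^\circ]\le\frac{\varepsilon}{16\pi}.$$

*Step* 2. Let $n$ be a large multiple of $1/\delta$, and let $\lambda\ge2$ be so large that $\gamma:=n^2/M(\lambda)^2\le1$. Below, $C$ denotes constants independent of $n$ and $\lambda$. Put

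$$L=\lceil\lambda\rceil,\qquad h=L(k+k^\perp),\qquad l=k-h.$$

Then $\lambda\le|l|\le|h|=\sqrt2L|k|$. Moreover $h^\perp\cdot l=-L|k|^2$ and $|h|^2-|l|^2=(2L-1)|k|^2$. Hence

$$|c(h,l)|\ge\frac{|k|}{8\pi}.\tag{5.3}$$

Fix a nonnegative $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=1$. Let $\chi_\gamma$ be the $1$-periodic function equal to $\gamma^{-1/2}\chi(t/\gamma)$ on $[0,1]$. Its companion $G(t)=\int_0^t(\chi_\gamma^2-1)\,d\tau$ vanishes at the integers and satisfies $|G|\le1$. Define $d=d^{\rm p}+d^{\rm c}$, where

$$d^{\rm p}(t)=\mathbf 1_{\{t\ge\delta\}}\,\chi_\gamma(nt)\;2\operatorname{Re}\Big(e_h-\frac{f^\circ(t)}{2c(h,l)}e_l\Big),\qquad d^{\rm c}(t)=\frac{G(nt)}nF^\circ(t).$$

Both $\chi_\gamma(nt)$ and $G(nt)$ vanish at the multiples of $\delta$. Therefore $d$ is elementary, with delay $\delta$.

The nonzero sums of two frequencies of $d^{\rm p}$ are $\pm k$, $\pm2h$, $\pm2l$ and $\pm(h-l)$. The last six differ from $\pm k$ and have modulus at least $\lambda$. Thus

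$$B(d^{\rm p},d^{\rm p})=-\chi_\gamma(nt)^2F^\circ+B^\sharp,$$

where $B^\sharp$ is carried by those six frequencies. Since $(d^{\rm c})'=(\chi_\gamma(nt)^2-1)F^\circ$, we obtain

$$d'+B(d,d)+F=(F-F^\circ)+(d^{\rm p})'+B^\sharp+B(2d^{\rm p}+d^{\rm c},d^{\rm c}).\tag{5.4}$$

*Step* 3. The mean of $\chi_\gamma(nt)^2$ over each interval $[i/n,(i+1)/n]$ is one. Also

$$\int_0^1\chi_\gamma(nt)\,dt\le\gamma^{1/2},\qquad\int_0^1\Big|\frac d{dt}\chi_\gamma(nt)\Big|\,dt\le Cn\gamma^{-1/2}=CM(\lambda).$$

Consequently the quantities

$$\sup\|d^{\rm p}\|_M,\quad\sup\|d^{\rm c}\|_M,\quad I(d^{\rm c}),\quad\sup\kappa_{d^{\rm c}},\quad\Lambda(d^{\rm p},d^{\rm c}),\quad\Lambda(d^{\rm c},d^{\rm c})$$

are all at most $C/n$. Furthermore,

$$I(d^{\rm p})\le\frac{Cn}{M(\lambda)},\qquad[(d^{\rm p})']\le C\lambda^{-4},\qquad[B^\sharp]\le C\lambda^{-3}.$$

By (5.3),

$$\Lambda(d^{\rm p},d^{\rm p})\le\frac{|k|}{|c(h,l)|}[F^\circ]+C\lambda^{-3}\le8\pi[F^\circ]+C\lambda^{-3}.$$

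Finally, let $E$ be the set of those $t$ for which the fractional part of $nt$ is less than $\gamma$. Then $|E|=\gamma$, and $\kappa_{d^{\rm p}}\le R\mathbf 1_E$ with $R^2=C\lambda^2M(\lambda)^2$. Hence

$$|E|\,(1+\Psi(R^2))\le Cn^2\,\frac{1+\Psi(\lambda^2M(\lambda)^2)}{M(\lambda)^2}.$$

We first take $n$ large, and then take $\lambda$ large along a sequence realizing (5.1). Together with (5.4), this gives (i)–(iv). □

THEOREM 5.1. *Assume* (5.1). *There are strong solutions $u^1,u^2,\dots$ of* (2.4), *all with the initial value $z(0)$ of law $\mu_\nu$, with the following properties.*

(a) *Any two of them differ almost surely and have different laws.*

(b) *The paths of $u^j-z$ are continuous for the norm $\|\cdot\|_M$.*

(c) *Each $u^j$ is of class $\Psi$, and the law of $u^j(t)$ is equivalent to $\mu_\nu$ for a.e. $t$.*

(d) *For every $T$,*

$$\lim_{N\to\infty}\sum_k\omega_k\,\mathbb E\int_0^T|B_k(P_Nu^j)-B_k(u^j)|\,dt=0.$$

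PROOF. *Step* 1. *The iteration.* Let $d^0$ be an elementary process and let $0<\varepsilon\le1$. Choose a sequence $(k_n)_{n\ge1}$ in $\mathbb Z^2_+$ that takes each value infinitely often. Given $d^0,\dots,d^n$, put

$$y^n=\sum_{i\le n}d^i,\qquad f^n=(y^n)'+\nu Ay^n+B(z+y^n).$$

Taking left derivatives, $f^n$ is progressively measurable. By (2.3) and (5.2), $[f^n]<\infty$.

For $n\ge1$, let $F^n$ be the part of $f^{n-1}$ in the modes $\pm k_n$. Lemma 5.1, applied to $F^n$ with a tolerance $\varepsilon_n\le\varepsilon4^{-n}$, provides $d^n$, $R_n$ and $E_n$. By (5.2) we can take $\varepsilon_n$ so small that

$$\nu[Ad^n]+2\Lambda(d^n,z)+2\sum_{i<n}\Lambda(d^n,d^i)\le4^{-n}.\tag{5.5}$$

We have

$$f^n-f^{n-1}=(d^n)'+B(d^n,d^n)+\nu Ad^n+2B(z+y^{n-1},d^n).$$

Hence (ii) and (5.5) give

$$[f^n-(f^{n-1}-F^n)]\le2\cdot4^{-n}.\tag{5.6}$$

This has two consequences. First, for $n>n_0$ the process $f^n$ differs by at most $4^{-n_0}$, in the norm $[\cdot]$, from $f^{n_0}$ with the modes $\pm k_{n_0+1},\dots,\pm k_n$ deleted. Letting $n\to\infty$ and then $n_0\to\infty$, we get

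$$[f^n]\to0.\tag{5.7}$$

Second, $[f^{n-1}-F^n]=[f^{n-1}]-[F^n]$, so summing (5.6) gives $\sum_n[F^n]\le[f^0]+1$. By (iii) and (5.5),

$$\sum_{i,n\ge0}\Lambda(d^i,d^n)+\sum_{n\ge0}\Lambda(d^n,z)<\infty.\tag{5.8}$$

*Step* 2. *The limit.* By (i), the series $y=\sum_nd^n$ converges uniformly in $\|\cdot\|_M$, and

$$y(0)=y(1)=0,\qquad\sup_{t,\Omega}\|y(t)-d^0(t)\|_M\le\varepsilon.\tag{5.9}$$

By (iv), with $\kappa_*=1+\sup_t\kappa_{d^0}(t)$,

$$\kappa(t):=\sum_{n\ge0}\kappa_{d^n}(t)\le\kappa_*+\sum_{n\ge1}R_n\mathbf 1_{E_n}(t).$$

Since $\sum_n|E_n|<\infty$, almost every $t$ belongs to only finitely many $E_n$. For such $t$ we have $\kappa(t)<\infty$, and so $y(t)\in\mathcal H^1$.

Put $u=z+y$. By (2.3), almost surely and for a.e. $t$,

$$u(t)\in\mathcal D,\qquad B(u)=B(z)+2B(z,y)+B(y,y).$$

From (5.8) and dominated convergence we obtain

$$[B(u)]<\infty,\qquad[B(z+y^n)-B(u)]\to0,\qquad[B(P_Nu)-B(u)]\to0.$$

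We integrate the definition of $f^n$ in time and use (5.7). Almost surely, for all $k$ and $t\le1$,

$$y_k(t)+\int_0^t\big(\nu|k|^2y_k+B_k(u)\big)\,d\tau=0.$$

Thus $u$ is a strong solution on $[0,1]$.

*Step* 3. *The marginals.* Let $t>0$ belong to only finitely many $E_n$. We apply Proposition A.2 to the variables $d^n(t)$, omitting those whose delay exceeds $t$, since they vanish. It shows that the law of $u(t)$ is equivalent to $\mu_\nu$ and that $\operatorname{Ent}_\Psi(u(t))\le\Psi(1+\kappa(t)^2/2)$. By the Cauchy–Schwarz inequality,

$$\tfrac12\kappa(t)^2\le\kappa_*^2+\sum_{n\ge1}2^nR_n^2\mathbf 1_{E_n}(t).$$

Subadditivity of $\Psi$ and (iv) now give

$$\int_0^1\operatorname{Ent}_\Psi(u(t))\,dt\le\Psi(1+\kappa_*^2)+\sum_{n\ge1}2^n|E_n|\Psi(R_n^2)<\infty.$$

*Step* 4. *Conclusion.* The process $y$ is a measurable nonanticipating functional of $z|_{[0,1]}$. On $[i,i+1]$, $i\in\mathbb N$, define $y$ by applying the same functional to $z(i+\cdot)$. Since $z$ is stationary and $y$ vanishes at the integers, $u=z+y$ is a global strong solution. Its marginals are $1$-periodic in $t$, and it satisfies (b)–(d).

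Let $u^j$ be the solution obtained from

$$d^0(t)=j\chi(t)(e_{(1,0)}+e_{(-1,0)}),\qquad\varepsilon=\frac1{2M(1)}.$$

Since $\max\chi\ge1$, at a maximum point of $\chi$ these processes $d^0$ are at mutual distance at least $4\varepsilon$ in $\|\cdot\|_M$. By (5.9), the solutions $u^j$ differ at that time, and so do their expectations. □

The exceptional times in (c) can be removed by a randomization.

COROLLARY 5.1. *Assume* (5.1), *and let $\Theta$ be uniform on $[0,1]$ and independent of $(z(0),w)$. There are infinitely many solutions starting from $z(0)$ and adapted to $\mathcal F_t\vee\sigma(\Theta)$, whose law at every time is equivalent to $\mu_\nu$ and which satisfy $\sup_{t\ge0}\operatorname{Ent}_\Psi(u(t))<\infty$.*

PROOF. Follow the solution $U$ of Section 4 up to time $\Theta$. Continue with the solution $u^j$ constructed from the initial value $U(\Theta)$ and the noise $w(\Theta+\cdot)-w(\Theta)$. The law at time $t$ is

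$$(1-t)^+\mu_\nu+\int_0^{t\wedge1}\operatorname{Law}(u^j(t-\vartheta))\,d\vartheta,$$

which is equivalent to $\mu_\nu$. Apply Lemma 3.1 on $[0,1]\times\mathcal S$, with $\mathbb P=d\vartheta\otimes\mu_\nu$ and with $\mathbb P'$ the joint law of $(\Theta,u(t))$. By periodicity of the marginals of $u^j$, this gives

$$\operatorname{Ent}_\Psi(u(t))\le\int_0^1\operatorname{Ent}_\Psi(u^j(\tau))\,d\tau+\Psi(1).\qquad\square$$

We can now combine the two halves. Given a space $\mathcal X\subset\mathcal S$, we say that *pathwise uniqueness holds for* $(\mathcal X,\Psi)$ if any two solutions of class $\Psi$ with paths in $C([0,\infty);\mathcal X)$, having the same Wiener process and the same initial value, coincide almost surely.

THEOREM 5.2. *Let $\nu>0$ and let $\Psi$ be a gauge.*

(a) *Pathwise uniqueness holds for $(\mathcal S,\Psi)$ if and only if*

$$\liminf_{r\to\infty}\Psi(r)/r>0.$$

(b) *Under* (4.3), *pathwise uniqueness holds for $(\mathcal B^{-s}_{pq},\Psi)$ if and only if*

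$$\liminf_{r\to\infty}\Psi(r)/r^{s/(1+s)}>0.$$

(c) *Pathwise uniqueness holds for $(\mathcal C^{0-},\Psi)$ if and only if*

$$\liminf_{r\to\infty}\Psi(r)/r^\theta>0\quad\text{for some }\theta>0.$$

*Whenever the condition fails, the corresponding class contains infinitely many strong solutions with different laws, driven by the same noise and starting from the same initial value of law $\mu_\nu$.*

PROOF. If $\liminf\Psi(r)/r^\theta>0$, then $r^\theta\lesssim1+\Psi(r)$, so solutions of class $\Psi$ are of class $L(\log L)^\theta$. Sufficiency in (a) and (b) is therefore given by Theorems 4.1 and 4.2. For (c), use Theorem 4.2 with $p=q=\infty$ and $s$ small.

For necessity we apply Theorem 5.1 with a suitable $M$.

(a) By concavity, $\Psi(r)/r$ decreases to zero. Let $M(\lambda)$ be the least integer $M\ge\lambda$ with $\Psi(M^2)\le\lambda^{-3}M^2$. This function is nondecreasing, and $\Psi(\lambda^2M(\lambda)^2)\le M(\lambda)^2/\lambda$. Hence (5.1) holds.

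(b) Take $M(\lambda)=\lambda^s$. With $r=\lambda^{2+2s}$, condition (5.1) says precisely that $\liminf\Psi(r)/r^{s/(1+s)}=0$. Moreover $\|x\|_{\mathcal B^{-s}_{pq}}\lesssim\|x\|_M$, so the solutions are continuous in $\mathcal B^{-s}_{pq}$.

(c) Since $\liminf\Psi(r)/r^{1/(4n)}=0$ for every $n$, we can choose $\lambda_n$ inductively so that $M_n=\lambda_n^{1/n}$ satisfies

$$M_n\ge M_{n-1}+1,\qquad\Psi(\lambda_n^4)\le M_n,$$

starting from $\lambda_0=M_0=1$. Put $M=M_n$ on $[\lambda_n,\lambda_{n+1})$. At $\lambda=\lambda_n$ the quotient in (5.1) is at most $2/M_n$, so (5.1) holds. Also $M(\lambda)\le\lambda^{1/n}$ for $\lambda\ge\lambda_n$. Hence $\|x\|_{\mathcal C^{-\varepsilon}}\lesssim\|x\|_M$ for every $\varepsilon>0$, and the solutions are continuous in $\mathcal C^{0-}$. □

REMARK 5.1. The proof of necessity in (b) does not use (4.3). In particular, for every $\theta<1$, uniqueness in the class $L(\log L)^\theta$ fails among solutions continuous in $\mathcal C^{-s}$, provided $s>\theta/(1-\theta)$. For these solutions $B(u)$ is locally integrable in time with values in $\mathcal C^{-4-s}$, so (2.4) holds in the sense of distributions. The exponent $1$ in Theorem 4.1 is thus optimal for distribution-valued solutions as well.

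For a fixed space $\mathcal B^{-s}_{pq}$ with $s>0$ that does not satisfy (4.3), our results place the critical exponent in $[s/(1+s),1]$. We do not determine its value.

## APPENDIX

We prove here the two auxiliary results. The first was used in Theorem 4.1. It relies on a cancellation in the coefficients (2.1), which compensates for the failure of the embedding $\mathcal H^1\subset L^\infty$.

PROPOSITION A.1. *For $g\in\mathcal H^1$ and $v\in\mathcal H^{1/2}$,*

$$|\langle B(g,v),A^{-1/2}v\rangle|\lesssim|g|_1|v|_0^2.$$

PROOF. Parseval's identity, Hölder's inequality and the embedding $H^{1/2}\subset L^4$ give, for nonnegative sequences on $\mathbb Z^2_0$,

$$\sum_{h+l+k=0}a_hb_lb_k\lesssim\Big(\sum_ha_h^2\Big)^{1/2}\sum_l|l|\,b_l^2.\tag{A.1}$$

By (A.1) and (2.2), the series

$$\langle B(g,v),A^{-1/2}v\rangle=\sum_{h+l+k=0}\frac{c(h,l)}{|k|}g_hv_lv_k$$

converges absolutely. We may therefore symmetrize it in $l$ and $k$. Using $h^\perp\cdot k=-h^\perp\cdot l$ and $|h|^2=|l|^2+|k|^2+2l\cdot k$, we find

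$$\frac12\Big(\frac{c(h,l)}{|k|}+\frac{c(h,k)}{|l|}\Big)=\frac{(h^\perp\cdot l)\,(|l|-|k|)\,(2l\cdot k-|l||k|)}{8\pi|h||l|^2|k|^2}.$$

The three factors in the numerator are bounded in modulus by $|h|\min(|l|,|k|)$, $|h|$ and $3|l||k|$, respectively. So the symmetrized coefficient is at most $|h|\,|l|^{-1/2}|k|^{-1/2}$ in modulus. Now apply (A.1) with $a_h=|h||g_h|$ and $b_l=|l|^{-1/2}|v_l|$. □

The second result is a quantitative form of the time-shifted Girsanov argument of [14].

PROPOSITION A.2. *Let $t>0$ and $0<\delta_n\le t$. Let $X^n$ be $\mathcal F_{t-\delta_n}$-measurable $\mathcal S$-valued random variables such that*

$$\sum_k(2\nu|k|^2+\delta_n^{-1})|X^n_k|^2\le\kappa_n^2,$$

*where the $\kappa_n\ge0$ are nonrandom and $\kappa=\sum_n\kappa_n<\infty$. Then the law of $X=z(t)+\sum_nX^n$ is equivalent to $\mu_\nu$, and*

$$\operatorname{Ent}_\Psi(X)\le\Psi(1+\kappa^2/2)$$

*for every gauge $\Psi$.*

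PROOF. Put $q_{n,k}=\int_0^{\delta_n}e^{-2\nu|k|^2\tau}d\tau$. The inequality $a/(1-e^{-a})\le1+a$ for $a>0$ gives $q_{n,k}^{-1}\le2\nu|k|^2+\delta_n^{-1}$. Define

$$\phi^n_k(\tau)=\mathbf 1_{(t-\delta_n,t]}(\tau)\,q_{n,k}^{-1}\,e^{-\nu|k|^2(t-\tau)}X^n_k.$$

This process is predictable, and

$$\int_0^te^{-\nu(t-\tau)A}\phi^n(\tau)\,d\tau=X^n,\qquad\int_0^t|\phi^n|_0^2\,d\tau=\sum_kq_{n,k}^{-1}|X^n_k|^2\le\kappa_n^2.$$

Hence $\phi=\sum_n\phi^n$ satisfies $\int_0^t|\phi|_0^2\,d\tau\le\kappa^2$. With $\tilde w=w+\int_0^\cdot\phi\,d\tau$, we have

$$X=e^{-\nu tA}z(0)+\int_0^te^{-\nu(t-\tau)A}\,d\tilde w(\tau).$$

By Novikov's criterion and Girsanov's theorem, $\tilde w$ is a cylindrical $(\mathcal F_\tau)$-Wiener process under the equivalent probability measure

$$\mathbb Q=\exp\Big(-\int_0^t\langle\phi,dw\rangle-\frac12\int_0^t|\phi|_0^2\,d\tau\Big)\,\mathbb P.$$

Moreover $\mathbb Q=\mathbb P$ on $\mathcal F_0$. So $X$ has law $\mu_\nu$ under $\mathbb Q$, and its law $\rho\,\mu_\nu$ under $\mathbb P$ is equivalent to $\mu_\nu$. Relative entropy does not increase under measurable maps, whence

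$$\int\rho\log\rho\,d\mu_\nu\le\mathbb E\log\frac{d\mathbb P}{d\mathbb Q}=\frac12\,\mathbb E\int_0^t|\phi|_0^2\,d\tau\le\frac{\kappa^2}2.$$

Since $\rho\log^+\rho\le\rho\log\rho+1$, the result follows from Jensen's inequality for the measure $\rho\,\mu_\nu$. □
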